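\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}

\title{A Plante--Thurston theorem for nilpotent group actions\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Nilpotent groups of orientation-preserving $C^2$-diffeomorphisms of the closed interval are Abelian (Plante--Thurston), and nilpotent groups of real-analytic diffeomorphisms of the two-sphere are metabelian (Ghys). We prove a theorem of this kind in every dimension: a torsion-free nilpotent group of real-analytic diffeomorphisms of a compact connected $n$-manifold has derived length at most $10n^2$. The same bound holds for groups of $C^\infty$-diffeomorphisms acting minimally or freely. The main tool is a control of distortion in arbitrary dimension, obtained from the asymptotic dimension of the group and from random partitions of finite graphs.
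\end{abstract}

\tableofcontents

\section{Introduction}

Actions of nilpotent groups on the closed interval are now well understood. Plante and Thurston \cite{PT} proved that nilpotent subgroups of $\mathrm{Diff}^2_+([0,1])$ are Abelian, while Farb and Franks \cite{FF} embedded every finitely generated, torsion-free nilpotent group into $\mathrm{Diff}^1_+([0,1])$. Castro, Jorquera and Navas \cite{CJN} found the critical H\"older exponent of the Farb--Franks actions, and Escayola and Kleptsyn \cite{EK} have recently computed the critical exponent of each group. Following \cite{DKN}, the rigidity part of these two works comes from a control of distortion along well-chosen paths in the group. This control rests on a one-dimensional fact: disjoint intervals have summable lengths.

Farb and Franks asked for an extension of the theory to higher-dimensional manifolds. There the nilpotence class cannot be bounded, even on surfaces, and the relevant invariant is the derived length. In dimension $n$, it is at most $n$ for connected nilpotent Lie groups \cite{ET} and for nilpotent groups of analytic germs \cite{MR}. Up to finite index, the same is true for finitely generated nilpotent groups of automorphisms of complex algebraic varieties \cite{CX,Ab}. For general groups of diffeomorphisms, the model result is Ghys' theorem that nilpotent groups of real-analytic diffeomorphisms of $\mathrm{S}^2$ are metabelian \cite{Gh}; see also \cite{FH} for area-preserving actions on surfaces. Ghys' proof goes through a finite orbit, which need not exist on other manifolds. We know of no bound in the literature for general compact manifolds of dimension at least three. Our first result gives one.

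Throughout, manifolds have no boundary, and $G^{(0)}=G$, $G^{(k+1)}=[G^{(k)},G^{(k)}]$ is the derived series.

\medskip
\noindent{\bf Theorem A.} {\em Let $G$ be a locally nilpotent group of real-analytic diffeomorphisms of a compact connected manifold of dimension $n$. Then every element of $G^{(10n^2)}$ has finite order. In particular, if $G$ is torsion-free, then its derived length is at most $10n^2$.}
\medskip

Nothing is assumed about the topology of the manifold, and the generators need not be close to the identity. If $G$ is finitely generated, the bound holds for a subgroup of finite index. One cannot do without finite index, since every finite group acts faithfully on some closed surface.

By the Lie--Kolchin--Malcev theorem, a solvable linear group in characteristic zero has a finite-index subgroup whose derived group is torsion-free and nilpotent. Hence, if such a group (for instance, a polycyclic one) acts faithfully and analytically on a compact connected $n$-manifold, then it has a finite-index subgroup of derived length at most $10n^2+1$.

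Analyticity enters only at the last step of the proof. Let us call a diffeomorphism {\em flat} at $x$ if it fixes $x$ and has the same Taylor series there as the identity. Theorem A follows from the next statement, which is the core of this work.

\medskip
\noindent{\bf Theorem B.} {\em Let $N$ be a finitely generated nilpotent group acting by $C^\infty$-diffeomorphisms on a manifold of dimension $n$, and let $X$ be a compact minimal set. Then $N^{(10n^2)}$ has a finite-index subgroup all of whose elements are flat at every point of $X$.}
\medskip

The difficulty is that derivatives may grow exponentially with the word length, whereas in a nilpotent group the pigeonhole principle only provides returns at a polynomial scale. We get around this by a dimension argument. Along an orbit, the derivative defines a Lipschitz map from $N$ into a Lie group whose dimension depends only on $n$. Hence $N$ contains connected sets of bounded codimension on which the derivative stays bounded. Along paths of length $L$ in such a set, distortion is controlled at a scale polynomial in $L$. This leads to a point which, at a whole sequence of scales, is almost fixed by generators of a subgroup of bounded corank. Deep commutators of these generators are closer to the identity than any power of the scale. Comparing consecutive scales then turns the approximate returns into exact ones.

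Theorem B also restricts smooth actions without any assumption of analyticity.

\medskip
\noindent{\bf Theorem C.} {\em Let $G$ be a torsion-free nilpotent group acting by $C^\infty$-diffeomorphisms on a manifold of dimension $n$, and let $X$ be a nonempty compact invariant set. If the action on $X$ is free, or is both faithful and minimal, then the derived length of $G$ is at most $10n^2$.}
\medskip

For example, let $N_d$ be the group of unitriangular integer matrices of size $d+1$ studied in \cite{CJN}. It acts freely and minimally on a Cantor set, namely its profinite completion. If $d\geq 2^{10n^2}$, then no free action of $N_d$ on a Cantor set embeds into a smooth action on an $n$-manifold.

We have not determined the optimal bound. In Theorem A it is at least $n$ (Remark \ref{lower}), and we expect this to be the correct value. Our method also leaves open the case of arbitrary volume-preserving $C^\infty$ actions, for which flat points cannot be excluded.

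\section{Existence of flat periodic points}

\subsection{A reminder on nilpotent groups}\label{nil}

Every finitely generated nilpotent group is a quotient of a torsion-free one, and the action in Theorem B is not assumed to be faithful. We may thus suppose from now on that $N$ is torsion-free.

Let $S$ be a finite symmetric generating set containing the identity. We write $|g|$ for the word length and use the right-invariant metric $d(g,g')=|g'g^{-1}|$, so that the Cayley graph joins $g$ to $sg$ for $s\in S$. By Malcev's theorem, $N$ is a cocompact lattice in a simply connected nilpotent Lie group $\mathbf N$. The dimension of its Lie algebra $\mathfrak n$ is the Hirsch length $h=h(N)$. Homomorphisms between such lattices extend to the Lie groups. We will use the following standard facts; see \cite[Chapter II]{Ra}, \cite[Chapter 6]{Se} and \cite{Gu}.

\begin{itemize}
\item[(N1)] Every subgroup $H$ of $N$ is finitely generated. The real span $\mathfrak h$ of $\log H$ is a Lie subalgebra of dimension $h(H)$, generated by the logarithms of any generating set of $H$. The subalgebra attached to $H^{(k)}$ is $\mathfrak h^{(k)}$.

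\item[(N2)] The additive group $\Lambda$ generated by $\log N$ is a lattice of $\mathfrak n$, and $\kappa\Lambda\subset\log N$ for some integer $\kappa\geq1$.

\item[(N3)] The group $N$ has polynomial growth, and its inclusion into $\mathbf N$ is a quasi-isometry for any right-invariant Riemannian metric. On $\mathbf N$, each of $\|\log g\|$ and the distance from $g$ to the identity is bounded by a polynomial in the other.

\item[(N4)] A subalgebra $\mathfrak h$ of codimension at most $k$ contains $\mathfrak n^{(k)}$. Indeed, it is joined to $\mathfrak n$ by a chain of subalgebras, each an ideal of codimension one in the next.
\end{itemize}

\subsection{Control of distortion along loops of frames}\label{loops}

Let $M$ be the manifold on which $N$ acts, and let $P$ be its frame bundle. A point of $P$ over $y\in M$ is a linear isomorphism $\omega:\R^n\to T_yM$. The group $N$ acts on $P$ by derivatives, and this action commutes with the right action of $\mathrm{GL}(n,\R)$. We fix complete Riemannian metrics on $M$ and $P$, and we set
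$$p:=\dim P=n(n+1),\qquad m:=p/2,\qquad c:=m+4p .$$
Notice that $c+n\leq 10n^2$.

Let $\Omega\subset P$ be compact and let $L\geq1$. An {\em $L$-loop} at $\omega\in\Omega$ consists of frames $\omega=\omega_0,\omega_1,\ldots,\omega_t=\omega$ in $\Omega$ and of generators $s_1,\ldots,s_t\in S$, where $t\leq L$, such that for all $i$,
\begin{equation}\label{step}
\dist(s_i\omega_{i-1},\omega_i)\leq L^{-3}\qquad\mbox{and}\qquad \dist(\omega_{i-1},s_i^{-1}\omega_i)\leq L^{-3}.
\end{equation}
Its {\em label} is the element $s_t\cdots s_1$ of $N$. The labels of the $L$-loops at $\omega$ form a finite symmetric set containing the identity. We denote by $H_L(\omega)$ the subgroup they generate. The next proposition is the main step, and its proof is postponed to \S\ref{frame}.

\begin{prop}\label{key}
One can choose the generating set $S$, a compact set $\Omega$ of frames over $X$, a frame $\omega\in\Omega$ and integers $A,L_1\geq2$ so that, letting $L_{j+1}:=L_j^A$, one has
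$$h\big(H_{L_j}(\omega)\big)\geq h-c\qquad\mbox{for all }j\geq1 .$$
\end{prop}

Fix these data, and let $x\in X$ be the base point of $\omega$. To a frame $\eta$ over $y$ we associate the chart $\phi_\eta(v):=\exp_y(\eta v)$. Set
$$\varepsilon_j:=L_j^{-1/2},\qquad \rho_j:=L_j^{-3/2}.$$
Given a sequence $(g_j)$ of elements of $N$, we look at its terms near $x$ after rescaling:
$$\hat g_j(y):=\rho_j^{-1}\,\phi_\omega^{-1}\, g_j\,\phi_\omega(\rho_j y).$$
We call the sequence {\em tame} if, on each ball of $\R^n$, the map $\hat g_j$ is defined for all large $j$ and satisfies uniformly
\begin{equation}\label{tame}
D^k(\hat g_j-\id)=O\big(\varepsilon_j^{\max\{1,k-1\}}\big)\qquad\mbox{for each }k\geq0 .
\end{equation}
We call it {\em negligible} if these derivatives are $O(\varepsilon_j^b)$ for every $b$. By the chain rule, the termwise product of two tame sequences is tame.

The following lemma is a version of the classical argument of Denjoy and Schwartz.

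\begin{lem}\label{distortion}
If $g_j$ is the label of an $L_j$-loop at $\omega$ for each $j$, then $(g_j)$ is tame.
\end{lem}

\begin{proof}
Write $L=L_j$ and $f_i:=\phi_{\omega_i}^{-1}\circ s_i\circ\phi_{\omega_{i-1}}$. By compactness, for $L$ large these maps are defined on a ball of fixed radius, on which their derivatives of each order are uniformly bounded. They depend smoothly on the two frames, and if $\omega_i=s_i\omega_{i-1}$, then $f_i(0)=0$ and $Df_i(0)=I$. Hence (\ref{step}) gives
$$|f_i(v)-v|\leq C(L^{-3}+|v|^2),\qquad \|Df_i(v)-I\|\leq C(L^{-3}+|v|).$$

Fix $R>0$ and consider $F_i:=f_i\circ\cdots\circ f_1$ on the ball of radius $RL^{-3/2}$. As long as an orbit stays in the ball of radius $(R+1)L^{-3/2}$, each step moves it by $O(L^{-3})$ and has derivative $I+O(L^{-3/2})$. There are at most $L$ steps. So for $L$ large the orbit never leaves that ball, and
$$F_i-\id=O(L^{-2}),\qquad DF_i-I=O(L^{-1/2}).$$

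We claim that $D^kF_i=O(L^{k-1})$ for all $k\geq1$. Let $k\geq2$ and assume this for lower orders. The chain rule expresses $D^kF_i$ as $(Df_i\circ F_{i-1})D^kF_{i-1}$ plus terms containing at least two derivatives of $F_{i-1}$ whose orders add up to $k$. Therefore
$$\|D^kF_i\|\leq\big(1+O(L^{-3/2})\big)\|D^kF_{i-1}\|+O(L^{k-2}),$$
and the claim follows by summing over $i$. Since $\hat g_j(y)=L^{3/2}F_t(L^{-3/2}y)$, these estimates give (\ref{tame}).
\end{proof}

The second ingredient is a quantitative form of the Epstein--Thurston bound, proved in \S\ref{local}.

\begin{prop}\label{negligible}
If $\mathcal G\subset N^{\mathbb N}$ is a subgroup consisting of tame sequences, then every element of $\mathcal G^{(n)}$ is negligible.
\end{prop}

\subsection{Proof of Theorem B}

Assume Propositions \ref{key} and \ref{negligible}, and fix $z\in N^{(10n^2)}\subset N^{(c+n)}$. We will show that a positive power of $z$ is flat at $x$. A quantity is said to be {\em polynomially bounded} if it is $O(L_j^a)$ for some $a$ independent of $j$.

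\medskip
\noindent{\bf Step 1.} {\em There are polynomially bounded integers $q_j\geq1$ such that $(z^{q_j})$ is negligible.}

\smallskip
Let $\mathfrak h_j$ be the Lie algebra of $H_{L_j}(\omega)$. By (N4) it contains $\mathfrak n^{(c)}$, so that $\log z\in\mathfrak h_j^{(n)}$ for all $j$. Choose $h$ labels of $L_j$-loops at $\omega$, with repetitions allowed, whose logarithms span the same vector space as those of all the labels. These logarithms generate $\mathfrak h_j$.

Let $\Phi$ be the free nilpotent group on $h$ generators with the same class as $N$, and let $\psi_j:\Phi\to N$ send the generators to the chosen labels. By Lemma \ref{distortion}, the sequence $(\psi_j(w))$ is tame for each $w\in\Phi$. By Proposition \ref{negligible}, it is negligible for each $w\in\Phi^{(n)}$.

Fix a finite symmetric generating set $\{w_i\}$ of $\Phi^{(n)}$ whose logarithms span its Lie algebra. The vectors $\log\psi_j(w_i)$ span $\mathfrak h_j^{(n)}$. They belong to $\Lambda$, and their norms are polynomially bounded because $|\psi_j(w_i)|=O(L_j)$. Cramer's rule thus provides polynomially bounded integers $q_j'\geq1$ and $a_{ij}$ such that
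$$q_j'\log z=\sum_i a_{ij}\log\psi_j(w_i).$$
Let $\kappa$ be the integer given by (N2) for the group $\Phi^{(n)}$. The element $\exp(\kappa\sum_i a_{ij}\log w_i)$ belongs to $\Phi^{(n)}$, and by (N3) its length in the $w_i$ is polynomially bounded. Its image under $\psi_j$ is $z^{q_j}$, where $q_j:=\kappa q_j'$.

Hence $z^{q_j}$ is a product of a polynomially bounded number of the elements $\psi_j(w_i)$. Work in the rescaled coordinates, in the $C^k$ norm on a fixed ball. If a partial product is within distance $1$ of the identity, then composing it with the next factor increases this distance by $O(\varepsilon_j^b)$, for every $b$. Summing these increments shows that $(z^{q_j})$ is negligible.

\medskip
\noindent{\bf Step 2.} {\em For large $j$, the element $u_j:=z^{q_j}$ fixes $x$.}

\smallskip
We now use the chart $\phi_\omega$ without rescaling. Let $\delta_j$ be the $C^1$ distance from $u_j$ to the identity on the ball of radius $\rho_j$. By Step 1, $\delta_j=O(L_j^{-b})$ for every $b$. On the other hand, $Q_j:=\max\{q_{j-1},q_{j+1}\}$ is polynomially bounded, because $L_{j+1}=L_j^A$.

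So for large $j$, the points $v_i:=u_j^i(0)$ with $0\leq i\leq Q_j$ stay in that ball, and the Mean Value Theorem gives
$$|(v_{i+1}-v_i)-(v_i-v_{i-1})|\leq\delta_j\,|v_i-v_{i-1}|\qquad(1\leq i<Q_j).$$
Every increment $v_{i+1}-v_i$ therefore differs from $v_1$ by at most $((1+\delta_j)^{Q_j}-1)|v_1|\leq|v_1|/2$. Consequently,
$$\tfrac12\, i\,|u_j(0)|\leq|u_j^i(0)|\leq\tfrac32\, i\,|u_j(0)|\qquad(1\leq i\leq Q_j).$$
Applying this to both sides of the identity $u_j^{q_{j+1}}=u_{j+1}^{q_j}$, we get
$$\frac{|u_j(0)|}{q_j}\leq3\,\frac{|u_{j+1}(0)|}{q_{j+1}}$$
for all large $j$. Hence $|u_j(0)|/q_j\leq3^i\delta_{j+i}$ for all $i\geq0$. The right-hand side tends to zero as $i\to\infty$, since $L_{j+i}$ grows doubly exponentially. Thus $u_j(0)=0$.

\medskip
\noindent{\bf Step 3.} {\em A positive power of $z$ is flat at $x$.}

\smallskip
Fix $k\geq1$ and consider the Lie group of invertible $k$-jets fixing $x$. For large $j$, the jet of $u_j$ equals $\exp\xi_j$, where $\xi_j=O(L_j^{-b})$ for every $b$. We have $\exp(q_{j+1}\xi_j)=\exp(q_j\xi_{j+1})$, and both exponents tend to zero. As the exponential is injective near zero, the sequence $\xi_j/q_j$ is eventually constant, hence eventually zero. So the $k$-jet of $u_j$ is trivial for all $j$ beyond an index depending on $k$.

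Choose $j_0$ so that $u:=u_{j_0}$ has trivial $1$-jet at $x$. For each $k$ and large $j$, the $k$-jet of $u^{q_j}=u_j^{q_{j_0}}$ is trivial. The group of $k$-jets tangent to the identity is torsion-free, so the $k$-jet of $u$ is trivial. Thus $u$ is flat at $x$.

\medskip
To conclude, notice that $x$ does not depend on $z$. The elements of $N^{(10n^2)}$ that are flat at $x$ form a subgroup containing a positive power of every element. Since $N^{(10n^2)}$ is finitely generated and nilpotent, this subgroup has finite index. It therefore contains a finite-index characteristic subgroup of $N^{(10n^2)}$, which is normal in $N$. The elements of the latter are flat along the orbit of $x$, hence on its closure $X$. \qed

\subsection{Proofs of Theorems A and C}

In both theorems, each $z\in G^{(10n^2)}$ belongs to $N^{(10n^2)}$ for some finitely generated, hence nilpotent, subgroup $N$ of $G$. Every nonempty compact invariant set contains a minimal set of $N$. By Theorem B, it thus contains a point at which some power $z^q$, with $q\geq1$, is flat.

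A real-analytic diffeomorphism of a connected manifold that is flat at one point is the identity. This proves Theorem A.

For Theorem C, suppose that $G^{(10n^2)}$ is nontrivial. As a normal subgroup of a nilpotent group, it contains a nontrivial central element $z$ of $G$. Then $z^q\neq1$ has a fixed point in $X$, so the action on $X$ is not free. Moreover, the fixed points of $z^q$ form a closed $G$-invariant set. If the action on $X$ is minimal, then $z^q$ acts trivially on $X$, and the action is not faithful. \qed

\begin{rem}\label{lower}
The bound in Theorem A cannot be smaller than $n$. The polynomial vector fields $\sum_i a_i(y_1,\ldots,y_{i-1})\,\partial/\partial y_i$ form a Lie algebra of derived length $n$. Finitely many of them generate the Lie algebra of a unipotent algebraic group of derived length $n$ acting faithfully on $\R^n$ (compare \cite{Ab}). By equivariant completion and resolution of singularities, the action extends to a smooth real projective variety. The component of the real locus containing $\R^n$ is the required compact manifold.
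\end{rem}

\section{Construction of a frame with many returns}\label{frame}

This section is devoted to Proposition \ref{key}. We assume that $h>c$, since otherwise there is nothing to prove.

\subsection{A reminder on asymptotic dimension}

The {\em $r$-components} of a subset of a metric space are the classes of points that can be joined, within the subset, by chains with steps of length at most $r$. We will say that $Y$ has {\em type $(k,r,R)$} if there are $h$ subsets $Y_1,\ldots,Y_h$ of $Y$ such that:
\begin{itemize}
\item[--] each point of $Y$ belongs to all but at most $k$ of them;
\item[--] all the $r$-components of each $Y_i$ have diameter at most $R$.
\end{itemize}
This property passes to subsets, and persists if $k$ or $R$ is increased or if $r$ is decreased. Counting dimension in this way goes back to Kolmogorov and Ostrand. The three rules below underlie the Hurewicz and union theorems for asymptotic dimension \cite{BD1,BD2,BDLM}. We include their proofs because we need the constants.

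\begin{itemize}
\item[(T1)] {\em Suppose that each point of $Y$ belongs to all but at most $k$ of the subsets $Y_1,\ldots,Y_h$, and that every $r$-component of each $Y_i$ has type $(k',r,R)$. Then $Y$ has type $(k+k',r,R)$.}

Indeed, replace $Y_i$ by the union of the $i$-th subsets of its $r$-components.

\item[(T2)] {\em If $Y$ has type $(k,r+2t,R)$ and each point of $W$ is within distance $t$ of a point of $Y$, then $W$ has type $(k,r,R+2t)$.}

Indeed, pull back the sets $Y_i$ by a map $W\to Y$ moving points by at most $t$.

\item[(T3)] {\em If $Y$ has type $(k,1,R)$ and $Y'$ has type $(k,R+2,R')$, then $Y\cup Y'$ has type $(k,1,R'+2R+2)$.}

Indeed, take the sets $Y_i\cup Y_i'$. Along a chain with steps at most $1$ in such a set, each stretch outside $Y_i'$ has diameter at most $R$. Hence all the visits to $Y_i'$ lie in a single $(R+2)$-component.
\end{itemize}

The asymptotic dimension of $N$ equals its Hirsch length $h$ \cite{DS}. In particular, for some integer $r\geq1$, the group $N$ is not a union of $h$ sets with uniformly bounded $r$-components. We now fix the generating set $S$ by replacing the initial one with its ball of radius $r$. Then
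\begin{equation}\label{asdim}
N\mbox{ does not have type }(h-1,1,R)\mbox{ for any }R.
\end{equation}
In the other direction we need the following upper bound.

\begin{lem}\label{lie}
Let $\mathbf G$ be a simply connected solvable Lie group with a right-invariant Riemannian metric, and let $\mathbf H$ be a connected Lie subgroup of dimension $k$. For each $r\geq1$ there is $R$ such that the subset $\mathbf H$ of $\mathbf G$ has type $(k,r,R)$. If $\mathbf G$ is nilpotent, then $R$ can be bounded by a polynomial in $r$ that does not depend on $\mathbf H$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Recall that connected subgroups of $\mathbf G$ are closed and simply connected. Let $\mathbf H'$ be a connected normal subgroup of codimension one in $\mathbf H$, and let $\xi$ be a unit vector in the Lie algebra of $\mathbf H$ orthogonal to that of $\mathbf H'$. Let $\varphi:\mathbf H\to\R$ be the homomorphism with kernel $\mathbf H'$ for which $\varphi(\exp t\xi)=t$.

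There is $\lambda$ such that the values of $\varphi$ at points within distance $r$ differ by less than $\lambda$. In the nilpotent case $|\varphi(g)|\leq\|\log g\|$, so $\lambda$ may be taken polynomial in $r$, independently of $\mathbf H$. Set
$$Y_i:=\big\{g\in\mathbf H:\ \lfloor\varphi(g)/\lambda\rfloor\not\equiv i \pmod h\big\}.$$
Each point of $\mathbf H$ misses exactly one of these sets. Let $W$ be an $r$-component of $Y_i$, and fix $g_0\in W$. Then $|\varphi(g)-\varphi(g_0)|\leq h\lambda$ on $W$. Since
$$g\in\exp\big((\varphi(g)-\varphi(g_0))\,\xi\big)\,\mathbf H'g_0 ,$$
the set $W$ lies within distance $h\lambda$ of $\mathbf H'g_0$, which is isometric to $\mathbf H'$. We conclude by the induction hypothesis at scale $r+2h\lambda$, followed by (T2) and (T1). These operations preserve polynomial bounds.
\end{proof}

\subsection{Large sets on which the derivative is bounded}

Let $\mathbf T$ be the group of upper-triangular $n\times n$ matrices with positive diagonal entries, endowed with a right-invariant Riemannian metric. It is simply connected and solvable, of dimension $m$. Fix a frame $\omega_*$ over a point of $X$. By the Gram--Schmidt process, we can write uniquely
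$$g\omega_*=e(g)\,\tau(g),\qquad e(g)\mbox{ an orthonormal frame},\quad\tau(g)\in\mathbf T .$$
For $s\in S$ we have $s\,e(g)=e(sg)\,\tau(sg)\tau(g)^{-1}$. The orthonormal frames over $X$ form a compact set, so the distance between $\tau(sg)$ and $\tau(g)$ is bounded by a constant $r_0\geq1$. By Lemma \ref{lie}, $\mathbf T$ has type $(m,r_0,R_0)$ for some $R_0$. We define the compact set
$$\Omega:=\big\{e\,\tau:\ e\mbox{ is an orthonormal frame over }X,\ \ \tau\in\mathbf T,\ \ \dist(\tau,1)\leq R_0\big\}.$$

A subset $Z$ of $N$ will be called {\em admissible} if it spans a connected subgraph of the Cayley graph and comes with a frame $\omega_Z$ such that $g\omega_Z\in\Omega$ for all $g\in Z$. We endow $Z$ with the path metric $d_Z\geq d$ of that induced subgraph.

\begin{lem}\label{large}
There is no $R$ such that every admissible $(Z,d_Z)$ has type $(h-m-1,1,R)$.
\end{lem}

\begin{proof}
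Pull back by $\tau$ the $h$ subsets of $\mathbf T$ given by its type. We obtain subsets $Y_1,\ldots,Y_h$ of $N$ such that each element misses at most $m$ of them. If $Z$ is a $1$-component of some $Y_i$, then $\tau(Z)$ has diameter at most $R_0$. Choose $g_0\in Z$ and let $\omega_Z:=\omega_*\tau(g_0)^{-1}$. For $g\in Z$ we have $g\omega_Z=e(g)\tau(g)\tau(g_0)^{-1}\in\Omega$, so $Z$ is admissible.

Subsets of $Z$ have the same $1$-components for $d$ and for $d_Z$. If an $R$ as in the statement existed, (T1) would thus show that $N$ has type $(h-1,1,R)$, contrary to (\ref{asdim}).
\end{proof}

\subsection{Proof of Proposition \ref{key}: a single scale}

Call a frame $\omega\in\Omega$ {\em $L$-poor} if $h(H_L(\omega))\leq h-c-1$. For an admissible set $Z$, let
$$Z_L:=\{g\in Z:\ g\omega_Z\mbox{ is $L$-poor}\}.$$
We will show that $Z_L$ has small dimension, with polynomial bounds. For this we use a lemma on finite graphs, whose proof is given in \S\ref{random}. Graphs carry their path metric, with infinite distance between different connected components.

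\begin{lem}\label{graph}
Given $C>0$, for all large $L$ every graph with at most $CL^{3p}$ vertices has type $(4p,L^{1/8},L/4)$.
\end{lem}

\begin{lem}\label{scale}
There are integers $a\geq1$ and $L_0\geq2$ such that, for all $L\geq L_0$ and every admissible $Z$, the subset $Z_L$ of $(Z,d_Z)$ has type $(h-m-1,L^{1/8},L^a)$.
\end{lem}

\begin{proof}
Let $K$ be a Lipschitz constant on $\Omega$ for all the elements of $S$. Partition $\Omega$ into $O(L^{3p})$ cells of diameter at most $L^{-3}/(K+1)$. Let $\Gamma$ be the graph whose vertices are the cells, with an edge labelled $s\in S$ from $\sigma$ to $\sigma'$ whenever $s\sigma\cap\sigma'\neq\emptyset$. The reverse edge is labelled $s^{-1}$.

For such an edge, any frame of $\sigma$ and any frame of $\sigma'$ satisfy both inequalities (\ref{step}). Hence a closed path of length at most $L$ based at a cell gives an $L$-loop at each frame of that cell, with the same sequence of generators.

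The map $\pi:Z\to\Gamma$ sending $g$ to the cell of $g\omega_Z$ is $1$-Lipschitz. Put $r:=L^{1/8}$, and let $\Gamma_1,\ldots,\Gamma_h$ be given by Lemma \ref{graph}. Each point of $Z_L$ misses at most $4p$ of the sets $Z_L\cap\pi^{-1}(\Gamma_i)$. Since $4p+(h-c-1)=h-m-1$, by (T1) it suffices to show that each $r$-component $W$ of one of these sets has type $(h-c-1,r,L^a)$.

Fix $g_0\in W$, and let $\sigma_0:=\pi(g_0)$ and $H:=H_L(g_0\omega_Z)$. Then $h(H)\leq h-c-1$. We claim that
\begin{equation}\label{coset}
d(g,Hg_0)\leq L\qquad\mbox{for all }g\in W.
\end{equation}
Let $W^+$ be the $r$-neighborhood of $W$ in $(Z,d_Z)$, which spans a connected subgraph. The set $\pi(W)$ has diameter at most $L/4$. So for $L$ large, each $\sigma\in\pi(W^+)$ can be reached from $\sigma_0$ by a path of length at most $L/3$. Choose such a path, taking the trivial one for $\sigma_0$, and let $\gamma_\sigma\in N$ be the product of its labels, written from right to left.

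Suppose that $g$ and $sg$ belong to $W^+$, with cells $\sigma$ and $\sigma'$. Then $\gamma_{\sigma'}^{-1}s\gamma_\sigma$ comes from a closed path at $\sigma_0$ of length at most $2L/3+1\leq L$, so it belongs to $H$. Moreover,
$$\gamma_{\sigma'}^{-1}(sg)g_0^{-1}=\big(\gamma_{\sigma'}^{-1}s\gamma_\sigma\big)\big(\gamma_\sigma^{-1}gg_0^{-1}\big).$$
Starting at $g_0$ and using the connectedness of $W^+$, we obtain $\gamma_{\pi(g)}^{-1}gg_0^{-1}\in H$ for all $g\in W^+$. This proves (\ref{coset}).

Now apply Lemma \ref{lie} to the subgroup $\exp\mathfrak h$ of $\mathbf N$. Together with (\ref{coset}), (N3) and (T2), it shows that $(W,d)$ has type $(h-c-1,L,L^{a'})$ for an exponent $a'$ depending only on $N$ and $S$. Let $W_1,\ldots,W_h$ be the corresponding subsets.

It remains to pass to the metric $d_Z$. An $r$-component of $W_i$ for $d_Z$ is contained in an $L$-component for $d$. Its cardinality is therefore at most that of the ball of radius $L^{a'}$ in $N$. Its $d_Z$-diameter is at most $r$ times its cardinality. As $N$ has polynomial growth, this is at most $L^a$ for a suitable $a$.
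\end{proof}

\subsection{Proof of Proposition \ref{key}: all scales at once}

Let $A:=8a+8$, $L_1:=\max\{L_0,6\}$ and $L_{j+1}:=L_j^A$. Suppose that the proposition fails for these choices. Then each frame of $\Omega$ is $L_j$-poor for some $j$.

The set of $L$-poor frames is open in $\Omega$. Indeed, there are finitely many words of length at most $L$. By compactness of $\Omega$, the frames at which a given word defines an $L$-loop form a closed set. Hence $H_L(\omega')\subset H_L(\omega)$ for all $\omega'$ close to $\omega$.

By compactness again, there is $J$ such that each frame of $\Omega$ is $L_j$-poor for some $j\leq J$. Thus every admissible set satisfies
$$Z=Z_{L_1}\cup\cdots\cup Z_{L_J}.$$
We claim that $Z_{L_1}\cup\cdots\cup Z_{L_j}$ has type $(h-m-1,1,2L_j^a)$ for each $j$. For $j=1$ this follows from Lemma \ref{scale}. The inductive step follows from the same lemma and (T3), because
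$$L_{j+1}^{1/8}=L_j^{a+1}\geq2L_j^a+2\qquad\mbox{and}\qquad L_{j+1}^a+4L_j^a+2\leq2L_{j+1}^a .$$
So every admissible set has type $(h-m-1,1,2L_J^a)$, which contradicts Lemma \ref{large}. \qed

\subsection{A probabilistic lemma on finite graphs}\label{random}

We now prove Lemma \ref{graph}. It is a single-scale form of the principle that polynomial growth bounds asymptotic dimension \cite{Pa}. The random partition we use is a standard one \cite{LS,Ba}.

Let $r:=L^{1/8}$ and $\beta:=L^{-3/4}$. Enumerate the vertices as $v_1,v_2,\ldots$, and let $\theta_1,\theta_2,\ldots$ be independent random non-negative integers with $\mathbb P(\theta_k\geq i)=(1-\beta)^i$. Assign each vertex to the first index $k$ for which it belongs to the closed ball $B(v_k,r\theta_k)$. Call a vertex $v$ {\em inner} if all the vertices of $B(v,r)$ are assigned to the same index. Each $r$-component of the set of inner vertices lies in a single ball $B(v_k,r\theta_k)$.

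Fix a vertex $v$, and condition on the first index $k$ for which $B(v_k,r\theta_k)$ meets $B(v,r)$. The only condition this imposes on $\theta_k$ is $\theta_k\geq i$, where $i$ is the least non-negative integer for which $B(v_k,ri)$ meets $B(v,r)$. If $\theta_k\geq i+2$, then $B(v,r)\subset B(v_k,r\theta_k)$ and $v$ is inner. Therefore
$$\mathbb P(v\mbox{ is not inner})\leq1-(1-\beta)^2\leq2\beta .$$

Perform this construction $h$ times independently, and let $\Gamma_1,\ldots,\Gamma_h$ be the resulting sets of inner vertices. The probability that some vertex misses more than $4p$ of them is at most
$$CL^{3p}\,2^h\,(2\beta)^{4p+1}=O(L^{-3/4}).$$
The probability that one of the random integers exceeds $L^{4/5}$ is at most $hCL^{3p}\exp(-L^{1/20})$. For $L$ large, there is thus an outcome in which neither event occurs. For this outcome, all the $r$-components of the sets $\Gamma_i$ have diameter at most $2rL^{4/5}=2L^{37/40}\leq L/4$. \qed

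\section{On nilpotent groups of maps close to the identity}\label{local}

It remains to prove Proposition \ref{negligible}. We will view a tame sequence as a single analytic map over a non-Archimedean field, namely Robinson's field of asymptotic numbers \cite{LR}. Over that field, maps close to the identity have logarithms, as in the $p$-adic method of \cite{CX,Ab}.

\subsection{A tame sequence defines a convergent power series}

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. For a real sequence $a=(a_j)$, let
$$\nu(a):=\lim_{\mathcal U}\frac{\log|a_j|}{\log\varepsilon_j}\in[-\infty,+\infty].$$
The ring $\{\nu>-\infty\}$ modulo the ideal $\{\nu=+\infty\}$ is a field containing $\R$. On it, $\nu$ is a valuation that vanishes on $\R\setminus\{0\}$. Let $\K$ be the completion of this field.

Let $\mathcal A$ be the ring of power series $f=\sum a_\alpha y^\alpha$ in $y=(y_1,\ldots,y_n)$ over $\K$ such that $\nu(a_\alpha)\to\infty$. It is an integral domain, complete for $\nu(f):=\min_\alpha\nu(a_\alpha)$. For tuples of series, $\nu$ denotes the minimum over the entries. If $F,F'\in\mathcal A^n$ have non-negative valuation, then the substitutions below converge, and
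\begin{equation}\label{subst}
\nu(f\circ F)\geq\nu(f),\qquad \nu(f\circ F-f\circ F')\geq\nu(f)+\nu(F-F').
\end{equation}

For a tame sequence $\mathbf g=(g_j)$, let $F_{\mathbf g}$ be the series whose coefficient of $y^\alpha$ is the class of the sequence $\partial^\alpha\hat g_j(0)/\alpha!$. By (\ref{tame}), we have $F_{\mathbf g}\in\mathcal A^n$ and $\nu(F_{\mathbf g}-y)\geq1$. If $E_j$ is the Taylor polynomial of $\hat g_j$ at $0$ of degree $b\geq1$, then (\ref{tame}) and Taylor's formula give, on each ball,
\begin{equation}\label{taylor}
D^k(\hat g_j-E_j)=O(\varepsilon_j^b)\qquad\mbox{for each }k\geq0 .
\end{equation}

Let $\mathbf g'$ be another tame sequence, with Taylor polynomials $E_j'$ of degree $b$. By (\ref{taylor}), the difference $\hat g_j\circ\hat g_j'-E_j\circ E_j'$ and all its derivatives are $O(\varepsilon_j^b)$. Together with (\ref{subst}), this shows that $\nu(F_{\mathbf g\mathbf g'}-F_{\mathbf g}\circ F_{\mathbf g'})\geq b$. As $b$ is arbitrary,
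$$F_{\mathbf g\mathbf g'}=F_{\mathbf g}\circ F_{\mathbf g'}.$$
Hence $U_{\mathbf g}f:=f\circ F_{\mathbf g^{-1}}$ defines an action of $\mathcal G$ by automorphisms of the $\K$-algebra $\mathcal A$. By (\ref{subst}), each operator $U_{\mathbf g}-1$ raises the valuation by at least $1$.

\subsection{The derived length is at most $n$}

Let $\mathcal M$ be the field of fractions of $\mathcal A$. The following lemma is known \cite{MR,MP}, and its idea goes back to \cite{ET,Gh}. We recall the short proof.

\begin{lem}\label{fields}
A nilpotent Lie algebra $\mathfrak g$ over $\mathbb Q$ contained in $\bigoplus_{i=1}^n\mathcal M\,\partial/\partial y_i$ satisfies $\mathfrak g^{(n)}=0$.
\end{lem}

\begin{proof}
We construct $\mathcal M$-subspaces $0=V_0\subset V_1\subset\cdots$ such that $V_i$ has dimension $i$, is spanned by $\mathfrak a_i:=\mathfrak g\cap V_i$, and satisfies $[\mathfrak g,V_i]\subset V_i$.

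Suppose that $V_i$ is given and $\mathfrak a_i\neq\mathfrak g$. By nilpotence there is $\zeta\in\mathfrak g\setminus\mathfrak a_i$ with $[\mathfrak g,\zeta]\subset\mathfrak a_i$. Let $V_{i+1}:=V_i+\mathcal M\zeta$. For $\xi\in\mathfrak g$, $f\in\mathcal M$ and $\eta\in f\zeta+V_i$, we have
\begin{equation}\label{bracket}
[\xi,\eta]\equiv\xi(f)\,\zeta\pmod{V_i}.
\end{equation}
In particular, $[\mathfrak g,V_{i+1}]\subset V_{i+1}$.

Now let $\eta\in\mathfrak a_{i+1}$. If $\xi\in\mathfrak a_i\cup\{\zeta\}$, then $[\xi,\eta]\in\mathfrak a_i$, so $\xi(f)=0$. These $\xi$ span $V_{i+1}$ over $\mathcal M$, hence $\xi(f)=0$ for all $\xi\in V_{i+1}$. By (\ref{bracket}), we get $[\mathfrak a_{i+1},\mathfrak a_{i+1}]\subset\mathfrak a_i$. The construction reaches $\mathfrak a_i=\mathfrak g$ in at most $n$ steps, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{negligible}]
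Let $\mathcal E_b$ be the space of $\K$-linear operators on $\mathcal A$ that raise the valuation by at least $b$. We have $\mathcal E_b\mathcal E_{b'}\subset\mathcal E_{b+b'}$, and $\mathcal E_1$ is complete for this filtration. Since $\nu$ vanishes on nonzero rationals, the series $\log(1+D)$ and $\exp D$ and the Baker--Campbell--Hausdorff series converge on $\mathcal E_1$, and satisfy their usual identities. Set $D_{\mathbf g}:=\log U_{\mathbf g}$, so that $U_{\mathbf g}^t=\exp(tD_{\mathbf g})$ for $t\in\mathbb Z$.

Modulo $\mathcal E_b$, this expression is a polynomial in $t$ with coefficients in a $\mathbb Q$-vector space. So we may compare coefficients in identities that hold for all integer exponents. We do so twice.

First, the term linear in $t$ in $U_{\mathbf g}^t(ff')=(U_{\mathbf g}^tf)(U_{\mathbf g}^tf')$ shows that $D_{\mathbf g}$ is a derivation. It is continuous and polynomials are dense in $\mathcal A$, so it equals $\sum_iD_{\mathbf g}(y_i)\,\partial/\partial y_i$.

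Second, if $k$ is the nilpotence class of $N$, then $\mathcal G$ is nilpotent of class at most $k$. Hence the group commutator
$$\big[U_{\mathbf g_0}^{t_0},[U_{\mathbf g_1}^{t_1},\ldots,U_{\mathbf g_k}^{t_k}]\cdots\big]$$
is trivial for all integers $t_i$. Its coefficient of $t_0\cdots t_k$ is the corresponding iterated Lie bracket of the $D_{\mathbf g_i}$, which therefore vanishes.

The Lie algebra $\mathfrak g$ generated over $\mathbb Q$ by the $D_{\mathbf g}$ is thus nilpotent, and $\mathfrak g^{(n)}=0$ by Lemma \ref{fields}. Let $\mathfrak g_i$ be the closure of $\mathfrak g^{(i)}$ in $\mathcal E_1$. By the Baker--Campbell--Hausdorff formula, $\exp\mathfrak g_i$ is a group whose commutators lie in $\exp\mathfrak g_{i+1}$. It follows that $U_{\mathbf g}=1$, and hence $F_{\mathbf g}=y$, for every $\mathbf g\in\mathcal G^{(n)}$. This holds for every choice of $\mathcal U$.

Finally, suppose that some $\mathbf g\in\mathcal G^{(n)}$ is not negligible. Then there are a ball, integers $k\geq0$ and $b\geq1$, and an infinite set of indices $j$ for which the supremum of $\|D^k(\hat g_j-\id)\|$ on that ball exceeds $\varepsilon_j^b$. Choose $\mathcal U$ containing this set, and let $E_j$ be the Taylor polynomial of $\hat g_j$ of degree $b+1$. As $F_{\mathbf g}=y$, the indices for which all the coefficients of $E_j-\id$ are smaller than $\varepsilon_j^{b+1}$ form a set of $\mathcal U$. Along that set, (\ref{taylor}) gives $D^k(\hat g_j-\id)=O(\varepsilon_j^{b+1})$ on the ball, a contradiction.
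\end{proof}

\end{document}
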